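\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,microtype}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{problem*}{Problem}

\DeclareMathOperator{\crr}{cr}
\DeclareMathOperator{\exc}{exc}
\newcommand{\A}{\mathcal{A}}
\newcommand{\IImin}{\ensuremath{\mathrm{II}^-}}

\title{Inapproximability and a time--space trade-off for untangling knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A diagram of the unknot may have to gain crossings before it can be untangled by Reidemeister moves. We show that the number of extra crossings needed is PSPACE-hard to approximate: it is PSPACE-hard to distinguish $n$-crossing diagrams that need none from those that need more than $n^{1/2-\varepsilon}$. In particular, untangling with at most $k$ extra crossings is PSPACE-complete for every fixed $k$.

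We also construct diagrams that need no extra crossings, but for which, for some $k\ge n^{1/2-\varepsilon}$, every untangling with at most $k$ extra crossings has exponential length, while $O(k)$ extra crossings allow an untangling of linear length. The hardness and the trade-off persist if any finite set of local moves is added to the Reidemeister moves.
\end{abstract}

\section{Introduction}

Few problems in algorithmic topology have received as much attention as \emph{unknot recognition}. It is decidable by the work of Haken~\cite{haken}, and it lies in NP~\cite{hlp} and in co-NP~\cite{lack-conp}. The most direct approach is to search for a sequence of Reidemeister moves that removes all crossings of the given diagram. Such a sequence uses two resources: the number of moves, and the number of crossings of the intermediate diagrams.

Much is known about the first resource. Lackenby~\cite{lack-poly} proved that polynomially many moves suffice, and he recently extended this to every fixed link type~\cite{lack-type}. De~Mesmay, Rieck, Sedgwick and Tancer~\cite{mrst} showed that minimizing the number of moves is NP-hard; see Koenig and Tsvietkova~\cite{kt} for links. Legrand-Duchesne, Rai and Tancer~\cite{lrt} then proved W[P]-completeness with respect to the \emph{defect}, which measures how far the number of moves exceeds the trivial lower bound.

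The second resource determines the size of the search space, and it is less understood. Diagrams that must grow before they can shrink go back to Goeritz~\cite{goeritz}. Dynnikov~\cite{dynnikov} proved that an $n$-crossing diagram of the unknot can be untangled through diagrams with $O(n^2)$ crossings. Burton et al.~\cite{burton} verified by exhaustive search that some diagrams need three extra crossings, and He and Lunel~\cite{helunel} generated diagrams that resist the standard simplification software. Lunel, de~Mesmay and Spreer~\cite{lms} showed that separating a split link may need $\Omega(\sqrt n)$ extra crossings. They record as a folklore conjecture that the number is unbounded for the unknot as well.

In this paper we carry the line of research of~\cite{mrst,lrt} over to the second resource, and we study how the two resources interact.

\paragraph{Diagrams and Reidemeister moves.}
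A \emph{diagram} $D$ is a generic closed curve in the plane, with a choice of the upper strand at each crossing. We write $\crr(D)$ for its number of crossings. Moves of type I create or remove a monogon. Moves of type II create or remove a bigon in which the same strand is on top at both corners; we call the removal a \IImin{} move. Moves of type III reverse a triangular face in which one of the three strands passes over the other two. An \emph{untangling} is a sequence of moves ending with the diagram without crossings.

The untanglings that we construct take place in the plane, while our lower bounds also hold for moves on the sphere. Either convention may therefore be used.

\paragraph{Parameterization via excess.}
The \emph{excess} of a sequence $(D_0,\dots,D_\ell)$ of diagrams is $\max_i\crr(D_i)-\crr(D_0)$. For a diagram $D$ of the unknot, let $\exc(D)$ be the least excess of an untangling of $D$.

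\begin{problem*}[\textsc{Unknotting via excess}]\ \\
\begin{tabular}{ll}
\textsc{Input} & A diagram $D$ of the unknot.\\
\textsc{Parameter} & $k$.\\
\textsc{Question} & Is $\exc(D)\le k$?
\end{tabular}
\end{problem*}

\begin{observation}
\textsc{Unknotting via excess} belongs to PSPACE.
\end{observation}
\begin{proof}
By Dynnikov's bound we may assume $k=O(\crr(D)^2)$. We guess the moves one at a time, store only the current diagram, and apply Savitch's theorem.
\end{proof}

With respect to the defect, each fixed value of the parameter gives a problem solvable in polynomial time~\cite{lrt}. With respect to the excess, even a very rough estimate is as hard as possible.

\begin{theorem}\label{t:main}
For every $\varepsilon>0$, it is PSPACE-hard to distinguish diagrams $D$ of the unknot with $\exc(D)=0$ from those with $\exc(D)>\crr(D)^{1/2-\varepsilon}$. For every fixed $k\ge0$, the problem \textsc{Unknotting via excess} is PSPACE-complete.
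\end{theorem}

\paragraph{Length versus excess.}
Our second theorem is unconditional. It shows that a constant factor in the excess can make the difference between linear and exponential length.

\begin{theorem}\label{t:tradeoff}
There is a constant $c$ with the following property. For every $\varepsilon>0$ there are $\delta>0$ and infinitely many diagrams $D$ of the unknot such that, for $n=\crr(D)$ and some $k\ge n^{1/2-\varepsilon}$,
\begin{enumerate}[(i)]
\item $\exc(D)=0$;
\item every untangling of $D$ with excess at most $k$ has at least $2^{n^\delta}$ moves;
\item some untangling of $D$ with excess at most $ck$ has at most $cn$ moves.
\end{enumerate}
\end{theorem}

Suppose that we also allow finitely many further local moves, each replacing a fixed tangle diagram by another diagram of the same tangle. Each of them is a composition of boundedly many Reidemeister moves. They can therefore change the excess only by an additive constant and the length only by a constant factor. Hence the hardness in Theorem~\ref{t:main} and the trade-off in Theorem~\ref{t:tradeoff} hold for every such system of moves.

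We do not improve Dynnikov's upper bound, and we do not know whether the exponent $1/2$ is optimal in either theorem.

\medskip

The proof has two ingredients. The first is a machine made of two layers of thick cables. Its states encode the solutions of a Boolean formula, and one of the states releases many crossings. The main difficulty is that extra crossings let any single strand violate the constraints of the machine. Over exponentially many moves, such violations could in principle add up. We exclude this by invariants of triples of strands.

These invariants make sense only if the strands have fixed ends, and a closed unknotted curve offers nothing to fix them to. The second ingredient, the \emph{anchor}, supplies the ends. It is a piece of chain mail containing marked points of the knot that unrelated strands cannot reach. The same marked points certify that the chain mail itself cannot be simplified.

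We build on some earlier ideas. Doubling a knotted arc and locking its ends goes back to Freedman, He and Wang~\cite{fhw}, and it was proposed in~\cite{burton} as a source of large excess. A loop that cannot pass over a large obstacle is the mechanism of~\cite{lms}, although our analysis is different. The invariants of triples are mod~2 Gauss diagram formulas in the spirit of Polyak's formula for the triple linking number~\cite{polyak}.

Section~\ref{s:construction} describes the reduction, and Section~\ref{s:easy} constructs the untanglings. Section~\ref{s:marked} introduces the marked points and states a theorem on tracking them. Section~\ref{s:sound} proves the lower bound modulo this theorem, whose proof is given in Section~\ref{s:track}.

\subsection{Reconfiguration of satisfying assignments}

A \emph{flip} changes the value of one variable in a solution of a Boolean formula, in such a way that the result is again a solution. We use the following result.

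\begin{theorem}[Gopalan, Kolaitis, Maneva and Papadimitriou~\cite{gkmp}]\label{t:gkmp}
It is PSPACE-complete to decide whether two given solutions of a 3-CNF formula are joined by a sequence of flips. Moreover, there are 3-CNF formulas with arbitrarily many variables $v$ and with two solutions that are joined, but only by sequences of $2^{\Omega(\sqrt v)}$ flips.
\end{theorem}

Let $\varphi$ be a 3-CNF formula with at most $N$ variables and at most $N$ clauses, and let $\sigma$ be a solution in which the variable $x_1$ is false. Let $d(\varphi,\sigma)\in\mathbb N\cup\{\infty\}$ be the least number of flips needed to make $x_1$ true.

Given an instance of Theorem~\ref{t:gkmp}, add a new variable $x_1$, and a clause $\neg x_1\vee\ell$ for every literal $\ell$ that is true in the target solution. This shows that deciding whether $d(\varphi,\sigma)<\infty$ is PSPACE-hard, and that there are instances with $2^{N^{\Omega(1)}}\le d(\varphi,\sigma)<\infty$.

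\begin{theorem}\label{t:reduction}
Given $(\varphi,\sigma)$ and an integer $k$ larger than a suitable absolute constant, we can construct, in time polynomial in $N$ and $k$, a diagram $D$ with $n$ crossings, where $k^2\le n=O(N^2k^2)$, such that the following holds.
\begin{enumerate}[(i)]
\item $D$ has an untangling with $O(n)$ moves and excess $O(k)$.
\item If $d(\varphi,\sigma)<\infty$, then $\exc(D)=0$.
\item If a sequence of $\ell$ moves with excess at most $k$ leads from $D$ to a diagram with fewer than $n$ crossings, then $d(\varphi,\sigma)\le N\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:tradeoff}]
Take $k=N^{\lceil1/\varepsilon\rceil}$. For large $N$ we get $k\ge n^{1/2-\varepsilon}$, and $n$ is polynomial in $N$. If $d(\varphi,\sigma)<\infty$, then $\exc(D)=0$; otherwise $\exc(D)>k$ by (iii). This proves Theorem~\ref{t:main}, since $k$ eventually exceeds any fixed value. The instances with $2^{N^{\Omega(1)}}\le d(\varphi,\sigma)<\infty$ give Theorem~\ref{t:tradeoff}.
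\end{proof}

Applied to one fixed instance with $d(\varphi,\sigma)=\infty$, Theorem~\ref{t:reduction} also gives diagrams with $\exc(D)=\Omega(\sqrt n)$, and hence the conjecture recorded in~\cite{lms}.

\section{Construction of the reduction}\label{s:construction}

Put $m:=100k+1$. The diagram $D$ will be the boundary of a thin band along a long arc $\kappa$, with its two tips stretched into loops.

\paragraph{Preprocessing.}
Repeating literals if necessary, we assume that each clause $K$ of $\varphi$ has the form $\ell_1\vee\ell_2\vee\ell_3$. We introduce new variables $y_{K,1},y_{K,2},y_{K,3}$ and replace $K$ by the clauses
\[
y_{K,1}\vee y_{K,2}\vee y_{K,3}\qquad\text{and}\qquad \ell_i\vee\neg y_{K,i}\vee0\quad(i=1,2,3).
\]
Call the resulting formula $\psi$, and extend $\sigma$ by giving $y_{K,i}$ the value of $\ell_i$.

Every solution of $\psi$ restricts to a solution of $\varphi$. Conversely, a flip for $\varphi$ can be simulated in $\psi$: switch off the new variables whose literals are about to become false, perform the flip, and switch on those whose literals have become true.

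We will also use one additional clause $x_1\vee r\vee0$. The symbol $r$ is called the \emph{reservoir}; it is not a variable. Both $r$ and $0$ count as positive literals.

\paragraph{Wires.}
We draw an oriented straight line segment, a \emph{wire}, for each variable, for $r$, and for each occurrence of $0$. The three wires of a clause will pass through a common \emph{clause point}.

The wires of the variables of $\varphi$ are horizontal, lie at distinct heights, and are oriented to the right. On each of them we choose the points of the clauses containing the variable, with positive occurrences in the left half and negative ones in the right half. The remaining clause points lie above all these wires. The wire of $y_{K,i}$ runs from the point of its positive occurrence to the point of its negative occurrence, and it is slightly prolonged at both ends. The wires of $r$ and $0$ are very short.

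On each variable wire we choose a point after all positive occurrences and before all negative ones. There we cross it by one more very short wire, its \emph{gauge}, which meets no other wire. The gauges and the wires of $0$ are called \emph{constant}. All choices are generic, so the clause points are the only triple points.

Each wire $w$ gets a nonzero normal vector $\nu_w$. The \emph{normal of a literal} is $\nu_w$ if the literal is positive and $-\nu_w$ if it is negated. We require that the three normals at each clause point sum to zero. For a clause $y_{K,1}\vee y_{K,2}\vee y_{K,3}$ this is possible because the three wires have distinct directions. Every other clause contains a private wire of $0$, whose direction and normal we choose accordingly.

\paragraph{Profiles.}
A \emph{profile} assigns to each wire $w$ a smooth function $f_w\colon w\to\mathbb R$ with simple zeros, as follows.
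\begin{itemize}
\item On a constant wire, $f_w$ is negative.
\item On a variable wire, $f_w$ has one zero, and it is positive after this zero.
\item On the wire of $r$, it has two zeros, and it is positive between them.
\end{itemize}
The \emph{value} of a literal at a clause point is $f_w$ if the literal is positive and $-f_w$ if it is negated. The profile is \emph{valid} if the three values at each clause point have a positive sum.

A profile \emph{represents} an assignment if the zero of each true variable precedes its gauge and all its clause points, the zero of each false variable follows them, and the zeros of $r$ surround its clause point. Then a literal has a positive value exactly if it is true or equal to $r$. We fix a valid profile representing $\sigma$ in which one value at each clause point is $4$, the other two are $\pm1$, and no zero lies on another wire.

For a very small $\eta>0$, the \emph{upper} and the \emph{lower curve} of $w$ consist of the points
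\[
p+\eta f_w(p)\,\nu_w/|\nu_w|^2\qquad\text{and}\qquad p-\eta f_w(p)\,\nu_w/|\nu_w|^2\qquad(p\in w),
\]
respectively. Upper curves pass over lower curves. At the point of a clause with wires $w_1,w_2,w_3$, the three upper curves cross \emph{cyclically}: the first passes over the second, the second over the third, and the third over the first. So do the three lower curves. All other crossings are resolved arbitrarily.

\paragraph{Anchors.}
Fix a plane drawing of the graph of the dodecahedron. It has girth five. Hence two vertices have at most one common neighbor, and a vertex not on a shortest path has at most one neighbor on that path. There are $1,3,6,6,3,1$ vertices at distances $0,\dots,5$ from a given vertex. For $j=2,3$, a vertex at distance $j$ has exactly one neighbor at each of the distances $j-1$, $j$ and $j+1$.

Around each vertex $C$ we draw a disk containing slightly more than half of each incident edge, and we call its boundary the \emph{ring} of $C$. The rings of adjacent vertices cross twice and form a clasp, that is, each is on top at one of the two crossings. All other pairs of disks are disjoint. For each neighbor $G$ of $C$ we choose a point $[C,G]$ on the ring of $C$ inside the disk of $G$, and we call it a \emph{station}. The three stations cut the ring into three arcs, one for each face at $C$. The arc that does not end at $[C,G]$ is \emph{opposite} to $G$.

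Let $C_1,\dots,C_{20}$ be a Hamiltonian cycle, with indices taken modulo $20$. Let $F_i$ be the face that contains the edge $C_iC_{i+1}$ but not $C_{i-1}$. Let $X_i$ be the neighbor of $C_{i+1}$ on $F_i$ other than $C_i$. Then $C_{i-1}C_iC_{i+1}X_i$ is a shortest path.

We replace the ring of $C_{i+1}$ by a \emph{coil}, which we denote by the same letter. This is an inward spiral in a thin neighborhood of the ring, with the crossings inherited from the ring. It starts at $[C_{i+1},X_i]$, heads away from the arc facing $F_i$, makes $m$ full turns, and then continues to $[C_{i+1},C_i]$, where it ends.

The end of the coil $C_i$ is joined to the start of the coil $C_{i+1}$ by a \emph{lead} $\lambda_i$. The lead leaves $[C_i,C_{i-1}]$ as if the coil went on, until it has crossed the coil $C_{i-1}$. It then runs through the middle of the disk of $C_i$ and crosses over all turns of $C_i$ on the arc opposite to $C_{i-1}$. This brings it into $F_i$, where it follows the outside of the coil $C_{i+1}$ to $[C_{i+1},X_i]$, crossing the coil $X_i$ as an additional outermost turn would.

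Since $F_i\ne F_{i+1}$, leads in a common face belong to disjoint edges. So there are at most two in each face, and leads cross each other only as strands of a clasp.

Finally, we make $F_{20}$ the outer face and cut $\lambda_{20}$ inside it. The resulting arc, or its mirror image, is an \emph{anchor}. It has an incoming and an outgoing end in the outer face. We fix a vertex $H$ of $F_{20}$ that is not incident with any edge $C_iC_{i+1}$ with $F_i=F_{20}$. No lead crosses or follows the arc of $H$ that faces $F_{20}$.

\paragraph{Cables.}
Along each upper or lower curve we lay a \emph{cable}. This is a zigzag consisting of $m$ parallel \emph{passes}, all very close to the curve and inheriting its crossings. At each end of the cable we put a tiny anchor. Every U-turn of the zigzag at this end \emph{hooks} the anchor: it passes over all turns of $H$ on the arc facing the outer face and returns under them.

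The first pass continues the outgoing end of one anchor. As $m$ is odd, the last pass ends at the other anchor, and we join it to the incoming end there. Mirroring the anchors if necessary, we can do so without new crossings. We call the arc formed by the two anchors and the cable a \emph{unit}.

\paragraph{Interconnecting the units.}
We order the units arbitrarily and join each to the next by a \emph{connector}. An initial connector leads to the first unit from a point next to an anchor of the last unit. A final connector leads from the last unit to a point next to an anchor of the first unit.

The connectors are simple polygonal arcs with boundedly many bends, in general position. They avoid the anchors, the clause points and the zeros of the profile, and they pass over all cables they meet. Their crossings with wires and with each other cut them into $O(N^2)$ pieces. We insert one tiny anchor into each piece, including the end pieces. This completes the arc $\kappa$.

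Take the boundary of a thin flat band along $\kappa$, so that each crossing of $\kappa$ gives four crossings. Each of the two tips of the band lies next to an anchor of a unit. We stretch the tip, above everything else, into a loop surrounding this anchor. The loop crosses the cable and the connector attached to that anchor, and nothing else. The result is the diagram $D$.

There are $O(N)$ wires and $O(N^2)$ anchors. Each anchor, with its hooks, and each pair of wires contributes $O(m^2)$ crossings. Thus $k^2\le n=O(N^2k^2)$, and $D$ can be computed in polynomial time.

\section{A reachable solution implies zero excess}\label{s:easy}

\begin{proof}[Proof of Theorem~\ref{t:reduction}(i)]
The part of $D$ surrounded by one of the loops can be drawn with $O(k)$ straight pieces. The loop lies on top, so we may shrink it over this part through convex curves. This takes $O(k^2)$ moves and creates $O(k)$ extra crossings at any one time. The tip is now free, and we retract the band along the whole of $\kappa$ by at most $n/2$ moves of type \IImin.
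\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:reduction}(ii)]
Consider a continuous family of valid profiles, fixed near the ends of the wires, and move the cables accordingly. If $\eta$ is small and the cables are thin enough, no tangencies occur.

Three upper curves could meet in a point only near a clause point, and validity excludes this. The same holds for lower curves. So at every triple point, the strands come from at least two of three layers: lower cables, upper cables and connectors. One of the three strands is then above both others. After a small perturbation, the motion is a sequence of moves of type III.

Every flip for $\psi$ is realized by such a family. Indeed, each clause of $\psi$ containing the flipped variable has another true literal, and the additional clause has the literal $r$. We first make the values of these literals very large, and then we move the zero of the flipped variable to its new place.

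If $d(\varphi,\sigma)<\infty$, we thus reach a profile in which $x_1$ is true. We make the value of $x_1$ in the clause $x_1\vee r\vee0$ very large. Now we can move the two zeros of $r$ next to each other, away from all other crossings. The two cables of $r$ then form a bigon that contains nothing else, and we separate them by \IImin{} moves.

This removes $8m^2$ crossings. For $k$ larger than an absolute constant, that is more than the $O(k)$ crossings needed to finish as in (i).
\end{proof}

\section{Marked diagrams}\label{s:marked}

\subsection{Segments and boxes}

We put a \emph{mark} on $\kappa$ at each passage of a coil through a station, including the two ends of the coil. We also put one at the tip of each U-turn of a cable. The marks at $[Y,G]$ are \emph{guarded} by the coil $G$, and the marks on U-turns are guarded by the coil $H$ that they hook. Each mark of $\kappa$ gives two \emph{ordinary} marks on $D$.

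The ordinary marks cut $D$ into arcs. The two arcs containing the loops are called \emph{lassos}, and we put one \emph{lasso mark} on each loop. The arcs between consecutive marks are \emph{segments}. They are of three kinds.
\begin{itemize}
\item \emph{Sides} run along a coil. Each coil gives two \emph{spirals} of $D$, each consisting of $3m+2$ sides.
\item \emph{Leads} run along some $\lambda_i$ with $i\ne20$.
\item All other segments are \emph{free}. The halves of $\lambda_{20}$ are end parts of free segments.
\end{itemize}
A segment \emph{meets} an anchor if one of its ends is guarded by a coil of this anchor. A \emph{hairpin} is the union of the two segments at an ordinary mark. A hairpin at a U-turn is a \emph{hook}.

A \emph{box} is a pair of arcs of one of the following kinds.
\begin{enumerate}[(B1)]
\item A hairpin at $[Y,G]$ and a hairpin at $[G,Y]$ in the same anchor.
\item A hook and a side that it hooks.
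\item A side and a segment that crosses it while leaving the middle of its coil.
\item Two free segments that cross in $D$, where a lasso counts as a single segment.
\end{enumerate}
A crossing between the two arcs is said to be \emph{in} the box, and its \emph{type} says which of the arcs is on top.

In $D$, a box of kind (B1) or (B2) contains one crossing of each type. A box of kind (B3) or (B4) contains a single crossing, with one exception. A pair of segments from the two cables of $r$ crosses twice, with the same type, and we call it a \emph{reservoir box}. By construction, every crossing of $D$ is in a box, no pair of segments belongs to two boxes, and the two arcs of a box of kind (B4) meet no common anchor.

\subsection{Histories}

A \emph{marked diagram} is a diagram with marks labelled as in $D$ and in the same cyclic order. Segments and boxes are carried over by their labels.

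A segment is \emph{dangerous} for an ordinary mark $\mu$ in two cases: if it does not meet the anchor guarding $\mu$, or if it belongs to one arc of a box whose other arc ends at $\mu$. A \emph{history} is a sequence of marked diagrams that starts with $D$ and in which each step is one of the following.
\begin{enumerate}[(H1)]
\item A Reidemeister move in a disk containing no mark.
\item A slide of an ordinary mark within its hairpin that passes no crossing with a dangerous segment.
\item A slide of a lasso mark along its lasso that preserves, in each box, the parity of the number of crossings of each type.
\end{enumerate}
A step (H2) moves no crossing into or out of a box. A step (H1) changes the contents of a box by two crossings of the same type, if at all. So the parities in (H3) are preserved along every history. In particular, every box other than a reservoir box always contains at least as many crossings as in $D$.

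A marked diagram in a history is \emph{full} if no reservoir box is empty. A segment is \emph{clean} if each of its crossings is in a box and each box involving it has exactly as many crossings as in $D$.

\begin{observation}\label{o:clean}
A full diagram has at least $n$ crossings. If it has at most $n+k$ crossings, then all but at most $4k$ segments are clean.
\end{observation}
\begin{proof}
By parity, a nonempty reservoir box has at least two crossings. So every box has at least as many crossings as in $D$. Hence the crossings in no box and the boxes with too many crossings number at most $k$ in total. Each of them spoils at most four segments.
\end{proof}

The following theorem is the heart of the argument. We prove it in Section~\ref{s:track}.

\begin{theorem}\label{t:track}
Consider a sequence of Reidemeister moves with excess at most $k$ from $D$ to a diagram with fewer than $n$ crossings. Some initial part of it can be completed, by inserting slides, to a history in which the last diagram is not full and all the others are full.
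\end{theorem}

\subsection{Invariants of triples}

Let $p,q,u$ be oriented arcs with ordinary marks as their ends and with no common segment. Let $N_p$ count the pairs $(c,c')$ such that $c$ is a crossing of $p$ with $q$, $c'$ is a crossing of $p$ with $u$, and $c$ precedes $c'$ along $p$. Let $N_p^*$ count those pairs in which $p$ is on top at both crossings. Define $N_q,N_q^*,N_u,N_u^*$ by permuting $(p,q,u)$ cyclically.

\begin{lemma}\label{l:triples}
Suppose that the segments of each of the three arcs are dangerous for the ends of the other two. Then the parities of
\[
N_p+N_q,\qquad N_q+N_u,\qquad N_p+N_p^*+N_q^*+N_u^*
\]
are preserved along every history. For the first sum, this remains true if only crossings of one type between $p$ and $q$ are counted.
\end{lemma}
\begin{proof}
Slides and moves of type I change none of the numbers. The two crossings of a move of type II have the same type and are consecutive on both strands, so such a move changes each number by an even amount.

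A move of type III matters only if it involves one strand from each of the three arcs. Then it changes each of $N_p,N_q,N_u$ by one. It also changes exactly one of $N_p^*,N_q^*,N_u^*$ by one, namely the one belonging to the top strand. Finally, the pairs affected in $N_p$ and in $N_q$ contain the same crossing of $p$ with $q$, which gives the last claim.
\end{proof}

\section{Small excess implies a reachable solution}\label{s:sound}

A \emph{selection} chooses, for each wire $w$, a segment $a_w$ along a pass of the upper cable and a segment $b_w$ along a pass of the lower cable. We orient both like $w$. In a marked diagram of a history, the selection is \emph{regular} if any two of its segments cross exactly as often as in $D$, except that $a_r$ and $b_r$ may be disjoint.

Different cables have different anchors, so Lemma~\ref{l:triples} applies to any three selected segments. For a regular selection, and for triples other than those containing both $a_r$ and $b_r$, it gives the following.
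\begin{enumerate}[(T1)]
\item If two segments are disjoint and both cross a third one, then their order along the third is as in $D$.
\item If three segments cross pairwise, then the orders of the crossings along them are either all as in $D$ or all reversed.
\item If they moreover cross cyclically, then these orders are as in $D$.
\end{enumerate}
For (T3), note that the types of the crossings are as in $D$ by parity, so all starred numbers vanish.

Let $u$ be a selected segment of a wire crossing $w$. The \emph{sign of $w$ at $u$} is $+$ if we meet $b_w$ before $a_w$ when traversing $u$ in the direction of $\nu_w$, and it is $-$ otherwise. Directions always refer to the position of the segments in $D$. In $D$, this sign is the sign of $f_w$.

A regular selection defines an assignment: a variable is true if its wire has sign $+$ at the upper segment of its gauge. In $D$, every selection defines $\sigma$.

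\begin{lemma}\label{l:sat}
The assignment defined by a regular selection satisfies $\psi$. If $a_r$ and $b_r$ are disjoint, then it makes $x_1$ true.
\end{lemma}
\begin{proof}
We first interpret the signs. By (T1), a constant wire has sign $-$ everywhere.

For a variable wire $w$, (T2) shows that the sign at $u$ is $+$ exactly if the crossing of $a_w$ with $b_w$ precedes $u$ along $a_w$. Let $u$ belong to another wire through a clause point of $w$. By (T1), the order of $u$ and the gauge along $a_w$ is as in $D$. Therefore sign $+$ at a positive occurrence implies that the variable is true, and sign $-$ at a negative occurrence implies that it is false.

Suppose that $a_r$ and $b_r$ are disjoint, and let $u$ belong to another wire through the clause point of $r$. Apply Lemma~\ref{l:triples} to $(a_r,b_r,u)$. The number $N_{a_r}$ equals $1$ in $D$ and $0$ now. So the order along $u$ is reversed, and the sign of $r$ at $u$ is $-$.

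Now consider a clause with wires $w_1,w_2,w_3$ and normals $n_1,n_2,n_3$, and abbreviate $a_i=a_{w_i}$ and $b_i=b_{w_i}$. If it is the clause containing $r$, assume that $a_r$ and $b_r$ are disjoint. For $u_i\in\{a_i,b_i\}$, call $(u_1,u_2,u_3)$ \emph{positive} if we meet $u_l$ before $u_i$ when traversing $u_j$ in the direction of $n_i$, where $\{i,j,l\}=\{1,2,3\}$.

For three lines $\langle n_i,\cdot\rangle=o_i$, this condition says that $o_1+o_2+o_3>0$, because $n_1+n_2+n_3=0$. So it does not depend on the ordering $(i,j,l)$ in $D$, and by (T2) it does not depend on it now. Since the profile is valid, (T3) shows that $(a_1,a_2,a_3)$ is positive and $(b_1,b_2,b_3)$ is not.

Replace the $a_i$ by the $b_i$ one at a time. We find $i$, $u_j$ and $u_l$ such that the triple is positive with $a_i$ and not positive with $b_i$. Along $u_j$, in the direction of $n_i$, we then meet $b_i$, $u_l$ and $a_i$ in this order. Thus the sign of $w_i$ at $u_j$ is $+$ if its literal is positive, and $-$ if it is negated. By the first part of the proof, $w_i$ is a variable wire and its literal is true.
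\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:reduction}(iii) modulo Theorem~\ref{t:track}]
Take the history given by Theorem~\ref{t:track}, and let $i\le\ell$ be its number of Reidemeister moves. Each cable has $2m>4k+3$ segments. By Observation~\ref{o:clean}, just before the $j$th move we can choose a selection $S_j$ of clean segments that avoid the disk of this move. It defines the same assignment before and after the move. The selection $S_1$ defines $\sigma$, since slides do not affect crossings between different cables.

Let $j<i$. Just before the $(j+1)$st move, every segment of $S_j$ or $S_{j+1}$ crosses each segment of every other cable as often as in $D$. So every mixture of $S_j$ and $S_{j+1}$ is regular. We pass from $S_j$ to $S_{j+1}$ by changing one wire at a time, changing each variable wire together with its gauge. By Lemma~\ref{l:sat}, the two assignments, restricted to $\varphi$, are joined by at most $N$ flips.

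The last step of the history is a \IImin{} move that empties a reservoir box. In $S_i$, replace the two segments of $r$ by the two segments of this box. After the move, the new selection is regular, it defines the same assignment as $S_i$, and its segments $a_r,b_r$ are disjoint. By Lemma~\ref{l:sat}, $x_1$ is true. Hence $d(\varphi,\sigma)\le N\ell$.
\end{proof}

\section{Tracking the marks}\label{s:track}

It remains to prove Theorem~\ref{t:track}. We keep each mark behind a clean turn of the coil that guards it. Before a move touches this turn, we hand the mark over to another one.

\paragraph{Guards and shelters.}
A \emph{guard} at a station $s=[G,Y]$ is an arc $g=e_1e_2e_3e_4$ of four consecutive clean sides of $G$ whose middle mark is at $s$. The sides $e_1$ and $e_4$ are opposite to $Y$. We call $e_2e_3$ the hairpin of $g$.

The \emph{wards} of $s$ are the hairpins at $[Y,G]$. In an anchor with hooks, we also fix one of the two stations at the ends of the hooked arc of $H$, and we count the hooks among its wards. Thus every ordinary mark is the middle of a ward of exactly one station.

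A ward $y$ need not be clean, but it crosses $e_2e_3$ exactly twice because $g$ is clean. The open subarc of $y$ between these two crossings is the \emph{shelter} $I(y,g)$.

A marked diagram in a history is \emph{guarded} if a guard has been chosen at every station so that each ordinary mark lies in its shelter. Then each of the two segments at a mark at $[Y,G]$ crosses the hairpin of the chosen guard at $[G,Y]$ exactly once. Until the proof of Theorem~\ref{t:track}, we work in a fixed guarded diagram and a fixed anchor $\A$.

\paragraph{Supports.}
The \emph{support} of a segment meeting $\A$ is the following path in the dodecahedron.
\begin{center}
\begin{tabular}{ll}
side from $[C,A]$ to $[C,B]$ & $A\,C\,B$\\
lead along $\lambda_i$ & $C_{i-1}C_iC_{i+1}X_i$\\
free segment along the outgoing end & $C_{19}C_{20}$\\
free segment along the incoming end & $C_1X_{20}$\\
free segment belonging to a hook on $\A$ & $H$
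\end{tabular}
\end{center}
Other segments have empty support. We will use three properties.
\begin{enumerate}[(S1)]
\item Every nonempty support is a shortest path.
\item A segment touches a spiral of every coil in its support. Indeed, it is part of such a spiral, is attached to one, or crosses a chosen guard on one.
\item A clean side of $C$ is crossed only by segments whose support contains $C$. This is read off from the list of boxes.
\end{enumerate}
Moreover, any two spirals of adjacent coils cross, by the parities in (B1).

Let $W$ be the union of the segments that do not meet $\A$. This set is connected. To see this, note that it consists of at most two arcs of the knot, one before $\A$ along $\kappa$ and one after it. If there are two, each contains a lasso. If $\A$ precedes the last unit, the initial lasso crosses the cable of the last unit. Otherwise the final lasso crosses the cable of the first unit. These crossings exist by the parities in (B4), and they join the two arcs.

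Every free segment meeting $\A$ touches $W$, again counting a lasso as a single segment. A lasso crosses a cable, and any other free segment touches a spiral of another anchor.

\paragraph{Closing up a guard.}
Let $g=e_1e_2e_3e_4$ be any guard at $s=[G,Y]$, not necessarily the chosen one. Let $Z\ne Y$ be a neighbor of $G$, and let $z$ be the hairpin of the chosen guard at $[Z,G]$. Each of $e_1$ and $e_4$ has one end at $[G,Z]$, so each crosses $z$ exactly once. The parts of $g$ and of $z$ between these two crossings form a closed curve $\Gamma_Z$ containing $e_2e_3$. We color its complement in checkerboard fashion.

Let $O_Z$ be the set of coils at distance at least two from both $G$ and $Z$. It contains the ten coils at distance at least three from $G$, which induce a connected graph, and each of its other coils is adjacent to one of these. So the union of the spirals of $O_Z$ is connected, and by (S3) it avoids $\Gamma_Z$. We call its color \emph{outside} and the other color \emph{inside}.

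\begin{lemma}\label{l:outside}
With the notation above, the following holds.
\begin{enumerate}[(i)]
\item If the support of a segment $x$ has at least two vertices and does not contain $G$, then $x$ lies outside $\Gamma_Z$ for some choice of $Z$.
\item The set $W$ lies outside $\Gamma_{Z_0}$ for some choice $Z_0$.
\item Let $y$ be a ward of $s$, and suppose that $Z=Z_0$ if $y$ is a hook. Then the part of $y$ inside $\Gamma_Z$ is exactly $I(y,g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By (S1), the support contains at most one neighbor of $G$. Choose a vertex $P$ of the support that is not adjacent to $G$, and choose it next to that neighbor if there is one. Since $P$ and $G$ have at most one common neighbor, one of the two choices of $Z$ is not adjacent to $P$. Then $P\in O_Z$, and $Z$ is not in the support. So $x$ avoids $\Gamma_Z$ by (S3), and it lies outside by (S2).

(ii) The paths $C_{19}C_{20}$ and $C_1X_{20}$ are disjoint, so one of them avoids $G$. By (i), the free segments with this support lie outside some $\Gamma_{Z_0}$. They touch $W$, which is connected and avoids $\Gamma_{Z_0}$.

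(iii) The supports of the two segments of $y$ do not contain $Z$, so $y$ avoids $z$. These segments share no box with $e_1$ or $e_4$. Hence $y$ crosses $\Gamma_Z$ only at the two ends of its shelter, and it suffices to show that one end of $y$ is outside.

If $y$ is a hairpin at $[Y,G]$, then one of its ends is followed by a side of $Y$ opposite to $G$. The support of this side consists of $Y$ and its two other neighbors, which belong to $O_Z$. So this side lies outside.

If $y$ is a hook, we follow the knot from $y$ towards the other anchor of the unit. We traverse further hooks on $\A$, each crossing $\Gamma_{Z_0}$ exactly twice, and then we arrive in $W$.
\end{proof}

\begin{lemma}\label{l:safe}
Let $y$ be a ward of $s$ with middle mark $\mu$, and let $g$ be a guard at $s$. No segment that is dangerous for $\mu$ crosses $I(y,g)$.
\end{lemma}
\begin{proof}
Let $x$ be dangerous for $\mu$. By Lemma~\ref{l:outside}(iii), it suffices to show that $x$ lies outside some $\Gamma_Z$, with $Z=Z_0$ if $y$ is a hook. If $x\subseteq W$, this is Lemma~\ref{l:outside}(ii).

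If $y$ is a hook, then every box with an arc ending at $\mu$ is of kind (B4) or comes from the other anchor of the unit. Its other arc lies in $W$, and we are done.

So let $\mu$ be at $[Y,G]$, and let $x$ meet $\A$. Then $x$ belongs to one arc of a box whose other arc ends at $\mu$, with a segment $e$. This box is not of kind (B4).

\emph{Kind (B1).} Let $[B',B]$ be the station at the other end of $e$. The support of $e$ runs from $G$ to $B$ and ends with the edge $B'B$, while the support of $x$ starts with this edge. By (S1), $G$ is closer to $B'$ than to $B$, whereas all vertices of the support of $x$ other than $B'$ are closer to $B$. As $G\ne B'$, Lemma~\ref{l:outside}(i) applies.

\emph{Kind (B2).} Here $Y=H$, and $x$ is a free segment with support $Y$. It avoids $\Gamma_{Z_0}$ and touches $W$, so it lies outside.

\emph{Kind (B3).} One of $e,x$ is a side of some $C_i$ opposite to $C_{i-1}$, and the other runs along $\lambda_i$. Comparing their supports shows that Lemma~\ref{l:outside}(i) applies, unless $x$ is the lead from $Y=C_i$ to $G=C_{i+1}$. In that case let $Z$ be the neighbor of $G$ other than $C_i$ and $X_i$. The lead shares boxes with sides of $C_{i-1}$, $C_i$ and $X_i$, but with no side of $G$ or $Z$. So it avoids $\Gamma_Z$. It touches a spiral of $C_{i-1}\in O_Z$, so it lies outside.
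\end{proof}

The next lemma allows us to change guards. It says that the clean turns of a coil are still nested.

\begin{lemma}\label{l:nested}
Let $g$ and $g'$ be guards at $s=[G,Y]$. Then either $I(y,g')\subseteq I(y,g)$ for all wards $y$ of $s$, or $I(y,g)\subseteq I(y,g')$ for all of them.
\end{lemma}
\begin{proof}
We may assume $g\ne g'$. Let $Z_1,Z_2$ be the neighbors of $G$ other than $Y$, and let $z_i$ be the hairpin of the chosen guard at $[Z_i,G]$. The hairpin of $g$ crosses each $z_i$ exactly once. Let $A$ be its open subarc between these two crossings.

The two remaining parts of this hairpin lie in the shelters of its two ends. By Lemma~\ref{l:safe}, no ward of $s$ crosses them. So all crossings of the hairpin with wards of $s$ lie on $A$. Define $A'$ for $g'$ in the same way. By cleanliness, $A'$ avoids both closed curves $\Gamma_{Z_1},\Gamma_{Z_2}$ built from $g$, and symmetrically for $A$ and $g'$.

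Let $f=f_1f_2f_3f_4$ be the chosen guard at $[Y,G]$. Its hairpin $y_0=f_2f_3$ is a ward of $s$. Suppose that $A'$ crosses $I(y_0,g)$. By Lemma~\ref{l:outside}(iii), the whole of $A'$ then lies inside both curves built from $g$. By the same lemma, $I(y,g')\subseteq I(y,g)$ for every ward $y$. The case in which $A$ crosses $I(y_0,g')$ is symmetric.

In the remaining case, $y_0$ crosses one of the arcs $A,A'$ twice and then the other one twice. We will find a $K_{3,3}$ minor in the diagram, which is impossible.

Let $X,X'$ be the neighbors of $Y$ other than $G$. The hairpin of the chosen guard at $[X,Y]$ crosses both $f_1$ and $f_4$. Let $T$ be the union of this hairpin, the part of $f$ before its first crossing with $A\cup A'$, and the part of $f$ after its last such crossing. Then $T$ is connected, and it reaches both $A$ and $A'$. By (S3) and cleanliness, the five sets $z_1,z_2,T,A,A'$ are pairwise disjoint.

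For $i=1,2$, let $Q_i\ne G$ be the neighbor of $Z_i$ on the face containing $Z_1GZ_2$, and put $Q_3:=X'$. Let $R_i$ be the neighbor of $Q_i$ at distance three from $G$. The spirals of the four coils at distance at least four from $G$ form a connected set $B_0$, which avoids the five sets.

The spirals of $R_i$ and $Q_i$ contain a path from $B_0$ to $z_1$, $z_2$ or $T$, for $i=1,2,3$ respectively. This path avoids the other four sets by (S3). Indeed, among the vertices $G,Y,X,Z_1,Z_2$, the vertex $Q_1$ is adjacent only to $Z_1$, the vertex $Q_2$ only to $Z_2$, the vertex $Q_3$ only to $Y$, and no $R_i$ is adjacent to any of them. Stop each path just before it first hits its target, and let $B$ be the union of $B_0$ and the three paths.

The six connected sets $z_1,z_2,T,A,A',B$ are pairwise disjoint, and each of the first three is adjacent to each of the last three. This is the required minor.
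\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:track}]
We build the history one Reidemeister move at a time. We maintain that the current diagram is guarded and that each chosen guard can be extended by three clean sides at both ends. We also keep the guards at least eight sides away from the ends of their spirals. All this can be arranged in $D$.

Suppose that the current diagram is full, and let $\Delta$ be a disk in which the next move takes place. It meets the knot in at most three arcs, each passing through at most two crossings. Every segment contains a crossing, so $\Delta$ meets at most twelve segments.

Call a segment \emph{bad} if it is not clean, if it meets $\Delta$, or if it is the first or last side of a spiral. By Observation~\ref{o:clean}, each spiral has at most $4k+14$ bad sides, out of more than $300k$. So at every station we can choose a new guard that extends by seven sides at both ends without containing a bad side.

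\medskip\noindent\emph{The lasso marks.}
For each lasso, choose a segment $u$ of the cable crossing it such that $u$ is not bad. Then $u$ crosses the lasso exactly once. Slide the lasso mark next to this crossing, outside $\Delta$. We check that this is a step (H3).

Only boxes of kinds (B1) and (B3) are affected. They come in pairs $(p_1,q)$ and $(p_2,q)$, where $p_1$ and $p_2$ meet at the lasso mark. Lemma~\ref{l:triples} applies to $p=p_1p_2$, $q$ and $u$. As $u$ is clean, it avoids $q$ and crosses $p$ only once. So $N_p+N_q$, restricted to one type, is the number of crossings of this type between $p$ and $q$ that precede $u$. By the lemma, it has the same parity as in $D$, where it is the corresponding number for the box $(p_1,q)$. The box $(p_2,q)$ then has the correct parities as well.

If both boxes had exactly as many crossings as in $D$, the slide therefore leaves their contents unchanged. So it changes no shelter, and it spoils no side except possibly the first or last side of a spiral.

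\medskip\noindent\emph{The ordinary marks.}
We treat the stations one at a time. At each of them, we slide the mark of every ward into its shelter for the new guard, next to an end of this shelter. This position is outside $\Delta$.

By Lemma~\ref{l:nested}, the old and the new shelters are nested. If the new ones are the smaller, we slide first and change the guard afterwards; otherwise we change the guard first. Either way the diagram stays guarded, and each slide stays within a current shelter. By Lemma~\ref{l:safe}, it is a step (H2).

We must check that the old and the new guards stay clean during this process. The slides do not change the contents of any box. Marks treated at the same station are never consecutive, and the marks of a spiral are treated at three stations. So, in total, any point of a spiral moves to a side at most three places away. Hence the old guards stay clean. At the end, each new guard extends at both ends by four sides that are clean and avoid $\Delta$.

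\medskip\noindent\emph{The move.}
Now $\Delta$ contains no mark, and we perform the move. It can spoil only segments that meet $\Delta$ and their neighbors along the knot. So the new guards still extend by three clean sides at both ends, and every ordinary mark is still in its shelter.

We continue as long as the diagram is full. By Observation~\ref{o:clean}, it stops being full at the latest when it has fewer than $n$ crossings. This proves Theorem~\ref{t:track} and completes the proof of Theorem~\ref{t:reduction}.
\end{proof}

\end{document}
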